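\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\daff}{d_{\rm aff}}
\newcommand{\dBM}{d_{\rm BM}}

\title[Stability for Affine Quermassintegrals]{Sharp Quantitative Stability for the Isoperimetric Inequality for Affine Quermassintegrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a sharp stability estimate for the isoperimetric inequality for affine quermassintegrals, conjectured by Lutwak and proved by Milman--Yehudayoff (\emph{J. Amer. Math. Soc.}, \textbf{36} (2023), 1061--1101). For projections of every dimension, the deficit is comparable to the square of an \(H^1\) distance from the ellipsoids. This yields the optimal exponent \(2\) for the symmetric difference and, for \(n\ge4\), the optimal exponent \((n+1)/2\) for the Banach--Mazur distance. We also decide, for all triples of indices but one, whether Lutwak's monotonicity conjecture holds near the ellipsoids.

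\medskip
\noindent{\it {\bf Key words:} Sharp quantitative stability, affine quermassintegrals, mixed volumes.}

\smallskip
\noindent{\it {\bf 2020 Mathematics Subject Classification:} Primary 52A40; Secondary 52A20, 52A39.}
\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric inequality belongs to a family of inequalities between the mean volumes of the projections of a convex body. Let \(n\ge2\) and let \(K\subset\R^n\) be a convex body, that is, a compact convex set with interior points. We write \(h_K\) for its support function, \(B\) for the unit ball and \(\kappa_k\) for the volume of the \(k\)-dimensional unit ball. Brackets \(\av{\cdot}\) denote the rotation invariant average over a sphere or over a Grassmannian \(G_{n,k}\). Set
\[
f_k(E):=\frac{\operatorname{vol}_k(P_EK)}{\kappa_k}\quad(E\in G_{n,k}),
\qquad w_k:=\av{f_k},
\]
where \(P_E\) is the orthogonal projection onto \(E\). Alexandrov's inequalities \cite[Chapter~7]{Sch14} state that
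\begin{equation}\label{eq:alex}
\av{h_K}=w_1\ge w_2^{1/2}\ge\dots\ge w_n^{1/n}.
\end{equation}
The comparison of the two ends is Urysohn's inequality, in which equality holds only for balls.

The stability of \eqref{eq:alex} has been studied at length. Fuglede \cite{Fug89} obtained sharp estimates for the isoperimetric deficit of convex bodies, Groemer--Schneider \cite{GS91} and Schneider \cite{Sch90} treated the other quermassintegrals, and Fusco--Maggi--Pratelli \cite{FMP08} proved the sharp quantitative isoperimetric inequality for arbitrary sets.

Lutwak \cite{Lut84} introduced an affine counterpart of \(w_k\) by replacing the average with a negative mean. Normalized to be equal to \(1\) on \(B\) and homogeneous of degree one, the \(k\)-th affine quermassintegral is
\begin{equation}\label{eq:Ik}
I_k(K):=\av{f_k^{-n}}^{-\frac1{nk}},\qquad 1\le k\le n .
\end{equation}
Thus \(I_n(K)=(|K|/\kappa_n)^{1/n}\) is the volume radius. Grinberg \cite{Gri91} proved that \(I_k\) is invariant under volume-preserving affine maps. Lutwak \cite{Lut88} conjectured, and Milman--Yehudayoff \cite{MY23} proved, that for \(1\le k\le n-1\)
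\begin{equation}\label{eq:MY}
I_k(K)\ge I_n(K),\quad\text{with equality if and only if \(K\) is an ellipsoid.}
\end{equation}
Since \(I_k\le w_k^{1/k}\), this strengthens the classical inequality \(w_k^{1/k}\ge w_n^{1/n}\). The case \(k=n-1\) is Petty's projection inequality, and for symmetric bodies the case \(k=1\) is the Blaschke--Santal\'o inequality.

For these two endpoint cases, stability estimates go back to B\"or\"oczky \cite{Bor10,Bor13}; see also Ball--B\"or\"oczky \cite{BB11}, Ivaki \cite{Iva15} and B\"or\"oczky--Patsalos--Saroglou \cite{BPS26}. At the endpoints \(f_k\) depends linearly on the support function or on the surface area measure of \(K\). For \(2\le k\le n-2\) it is linear in neither, and we know of no earlier stability estimate for \eqref{eq:MY}, with any exponent. On the functional side, sharp stability for affine Sobolev inequalities was recently proved by Fan--Li--Zhang \cite{FLZ-frac,FLZ-I,FLZ-II} and by Frank--Li--Yang \cite{FLY26}. Here we carry their treatment of negative means over to \eqref{eq:Ik}, and obtain the sharp stability of \eqref{eq:MY} for all \(k\).

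Define the deficit and the distance from the ellipsoids by
\[
\delta_k(K):=\frac{I_k(K)}{I_n(K)}-1,
\qquad
\daff(K):=\inf_T\|h_{TK}-1\|_{H^1}.
\]
Here \(T\) runs over the invertible affine maps, and \(\|u\|_{H^1}^2=\av{u^2+|\nabla u|^2}\) on \(\Sn\). Shrinking \(TK\) to the origin shows that \(\daff(K)\le1\).

The main theorem determines the size of the deficit up to constants.

\begin{theorem}\label{thm:main}
Let \(1\le k\le n-1\). There are \(c_n,C_n>0\) such that every convex body \(K\subset\R^n\) satisfies
\begin{equation}\label{eq:main}
c_n\,\daff(K)^2\le\delta_k(K)\le C_n\,\daff(K)^2 .
\end{equation}
\end{theorem}

In particular, the \(n-1\) deficits are comparable to one another. The constant \(c_n\) comes from a compactness argument and is not explicit.

Let \(\mathcal A(K)\) be the infimum of \(|K\triangle\mathcal E|/|K|\) over the ellipsoids \(\mathcal E\) with \(|\mathcal E|=|K|\). Let \(\dBM(K)\) be the least \(\lambda\) such that \(K\) contains an ellipsoid \(\mathcal E\) and lies in a translate of \(\lambda\mathcal E\). By John's theorem, \(\dBM(K)\le n\).

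\begin{corollary}\label{cor:metrics}
Let \(1\le k\le n-1\). There is \(c_n>0\) such that, for every convex body \(K\subset\R^n\),
\[
\delta_k(K)\ge c_n\,\mathcal A(K)^2
\qquad\text{and, if \(n\ge4\),}\qquad
\delta_k(K)\ge c_n\bigl(\dBM(K)-1\bigr)^{\frac{n+1}2}.
\]
Neither exponent can be lowered.
\end{corollary}

Lutwak also conjectured the affine version of the whole chain \eqref{eq:alex}, namely \(I_j\ge I_k\) for \(j<k\); see \cite{Lut88,Gar06,MY23}. Chen--Li--Xi--Xu \cite{CLXX26} disproved this when \((j+2)(k+2)<n+2\), by perturbing the ball with a spherical harmonic of degree four. The local analysis behind Theorem~\ref{thm:main} shows that their threshold is the exact one near the ellipsoids.

\begin{theorem}\label{thm:chain}
Let \(1\le j<k\le n\).
\begin{enumerate}
\item[(i)] If \((j+2)(k+2)>n+2\), there are \(\eps_n,c_n>0\) such that every convex body with \(\dBM(K)\le1+\eps_n\) satisfies
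\[
\frac{I_j(K)}{I_k(K)}-1\ge c_n\,\daff(K)^2 .
\]
\item[(ii)] If \((j+2)(k+2)\le n+2\) and \((n,j,k)\ne(10,1,2)\), there are smooth convex bodies arbitrarily close to \(B\) with \(I_j(K)<I_k(K)\).
\end{enumerate}
\end{theorem}

No regularity of \(K\) is assumed in (i). In (ii), only the case \((j+2)(k+2)=n+2\) is new. We do not decide the triple \((10,1,2)\).

\subsection{Strategy of the proof}

We follow the Bianchi--Egnell scheme \cite{BE91} in the affine form given to it in \cite{FLZ-I}, from which we take three ideas. The second variation of a negative mean is that of the ordinary mean minus a variance. A Funk--Hecke computation shows that this variance cancels the classical Hessian in degree two and nowhere else. An affine normalization then restores compactness.

Write \(h_K=1+u\). For smooth perturbations of the ball, the Hessian of \(\log(I_j/I_k)\) is
\[
Q(u)=\frac{k-j}2\,\cD(u)-\cR(u),
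\]
where \(\cD\) is a Dirichlet form on the sphere and \(\cR\) is the variance correction.

The obstacle is that \(Q\) does not approximate the deficit of a general convex body near \(B\). The volume of a projection is a polynomial in \(\nabla^2u\), and \(\nabla^2u\) need be neither small nor bounded. The terms of degree three and higher can therefore be as large as the quadratic one. Since \(\cR\) has to be absorbed with the right constant, a rough lower bound for the classical deficit is not enough either.

We deal with this in two steps. First, Urysohn's inequality inside each subspace gives a sign to the nonlinear part of \(f_k\), and this makes its contribution to the variance negligible. The ordinary means are kept exactly, in terms of the second differences
\[
D_a=2w_{a+1}-w_a-w_{a+2}.
\]
Second, we use the Alexandrov--Fenchel inequality as a Cauchy--Schwarz inequality, in the spirit of \cite{Sch90}, to prove that
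\[
D_a\ge\cD(\phi)-o\bigl(\|u\|_{H^1}^2\bigr)
\]
for every \(a\), where \(\phi\) is the part of \(u\) of bounded frequency. This absorbs \(\cR\) at low frequencies. At high frequencies the single term \(D_0=\cD(u)\) suffices.

Section~\ref{sec:variation} contains the expansion of \(I_k\) and reduces the local estimate to Proposition~\ref{prop:coercive}, which is proved in Section~\ref{sec:coercive}. Section~\ref{sec:global} contains the compactness argument and the proofs of Theorem~\ref{thm:main}, Corollary~\ref{cor:metrics} and Theorem~\ref{thm:chain}(i). The spectral computations and the proof of Theorem~\ref{thm:chain}(ii) are in Section~\ref{sec:spectral}. Unless stated otherwise, constants depend only on \(n\).

\section{Second variation of the affine quermassintegrals}\label{sec:variation}

Let \(v\) be the mixed volume divided by \(\kappa_n\). We regard it as a symmetric \(n\)-linear form on differences of support functions, so that \(B\) corresponds to the function \(1\). The notation \(h[a]\) stands for \(a\) copies of \(h\). We use the following facts from \cite[Chapters~5 and~7]{Sch14}.

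Mixed volumes of convex bodies are monotone, and Kubota's formula reads \(w_a=v(h_K[a],1[n-a])\), with \(w_0=1\). If \(h_2,\dots,h_n\) are support functions, then
\begin{equation}\label{eq:sup}
|v(f,h_2,\dots,h_n)|\le\|f\|_\infty\,v(1,h_2,\dots,h_n).
\end{equation}
Moreover,
\begin{equation}\label{eq:D}
-v(f,g,1[n-2])=\cD(f,g):=\frac{\av{\nabla f\cdot\nabla g}}{n-1}-\av{fg},
\end{equation}
and we write \(\cD(f)=\cD(f,f)\). Finally, let \(\mathcal C\) be an \((n-2)\)-tuple of support functions, and suppose that \(f+M\) is a support function for some constant \(M\). The Alexandrov--Fenchel inequality for the pair \(f+M\), \(1\) is equivalent to
\begin{equation}\label{eq:AF}
v(f,f,\mathcal C)\,v(1,1,\mathcal C)\le v(f,1,\mathcal C)^2 .
\end{equation}

Let \(\cH_\ell\) be the space of spherical harmonics of degree \(\ell\), and let \(u_\ell\) be the component of \(u\) in \(\cH_\ell\). Then
\begin{equation}\label{eq:Dspec}
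\cD(u)=\sum_{\ell\ge0}\frac{(\ell-1)(n+\ell-1)}{n-1}\av{u_\ell^2}.
\end{equation}
For \(E\in G_{n,i}\), let \(R_iu(E)\) be the average of \(u\) over \(\Sn\cap E\). Then \(\av{R_iu}=\av u\) and \(\av{(R_iu)^2}\le\av{u^2}\). Fix \(1\le j<k\le n\). On functions of mean zero we define
\begin{equation}\label{eq:R}
\cR(u):=\frac{n+1}2\Bigl(j\av{(R_ju)^2}-k\av{(R_ku)^2}\Bigr),
\qquad
Q(u):=\frac{k-j}2\,\cD(u)-\cR(u).
\end{equation}

\subsection{Nonlinear estimate}

From now on we write
\[
h=h_K=1+u,\qquad \eps=\|u\|_\infty,\qquad \sigma=\|u\|_{H^1}.
\]
Suppose that \(\eps\le1/2\). For almost every \(\theta\), the point \(h(\theta)\theta+\nabla u(\theta)\) belongs to \(K\subset(1+\eps)B\). Hence
\begin{equation}\label{eq:grad}
|\nabla u|^2\le(1+\eps)^2-(1-\eps)^2=4\eps,
\qquad\text{and so}\qquad \sigma^2\le5\eps .
\end{equation}

We first compare \(h\) with the radial function \(\rho\) of \(K\).

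\begin{lemma}\label{lem:radial}
There is \(\eps_0\in(0,1/2]\) such that, if \(\eps\le\eps_0\), then
\[
0\le\av{h-\rho}\le C\sigma^2,
\qquad
I_n(K)\ge\av h-C\sigma^2 .
\]
\end{lemma}

\begin{proof}
Fix \(\theta\in\Sn\). For \(z\in\theta^\perp\), put
\[
g(z)=h_K(\theta+z),\qquad g_0(z)=\sqrt{1+|z|^2},\qquad \widetilde u=g-g_0 .
\]
The function \(g\) is convex, and its minimum is \(\rho(\theta)\). Let \(z_0\) be a minimum point and \(r=|z_0|\). Since \((1-\eps)g_0(z_0)\le g(0)\le1+\eps\), we have \(r\le1/2\) if \(\eps_0\) is small. If \(r=0\), then \(\rho(\theta)=h(\theta)\).

Suppose that \(r>0\), and let \(y\in\theta^\perp\) with \(|y|\le r/2\). By convexity,
\begin{equation}\label{eq:extrapolate}
\rho(\theta)=g(z_0)\ge2g(z_0+y)-g(z_0+2y).
\end{equation}
Since \(\nabla^2g_0\le I\),
\[
2g_0(z_0+y)-g_0(z_0+2y)\ge g_0(z_0)-|y|^2\ge1+\frac{r^2}{12}.
\]
Let \(\mathsf M\) be the Hardy--Littlewood maximal function of \(|u|+|\nabla u|\) on \(\Sn\). Integrating \(\nabla\widetilde u\) along rays from the origin shows that the average of \(|\widetilde u-\widetilde u(0)|\) over \(\{|z|\le2r\}\) is at most \(Cr\,\mathsf M(\theta)\). The same bound, with another constant, holds for the averages over the balls of center \(z_0\) and radii \(r/2\) and \(r\). Averaging \eqref{eq:extrapolate} over \(y\), we find
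\[
\rho(\theta)\ge1+u(\theta)+\frac{r^2}{12}-Cr\,\mathsf M(\theta)\ge h(\theta)-C\,\mathsf M(\theta)^2 .
\]
The maximal theorem and the inequality \(\rho\le h\) give the first claim. The second follows from \(I_n(K)=\av{\rho^n}^{1/n}\ge\av\rho\).
\end{proof}

Assume in the rest of this section that \(\av u=0\) and \(\eps\le\eps_0\). Then \(w_0=w_1=1\), and \eqref{eq:alex} and Lemma~\ref{lem:radial} give
\begin{equation}\label{eq:w}
0\le1-w_i\le C\sigma^2,\qquad 0\le i\le n .
\end{equation}
For \(0\le a\le n-2\), set
\begin{equation}\label{eq:Da}
D_a:=2w_{a+1}-w_a-w_{a+2}=-v\bigl(u,u,h[a],1[n-2-a]\bigr).
\end{equation}
Then \(D_0=\cD(u)\) and \(|D_a|\le C\sigma^2\). Summing twice,
\begin{equation}\label{eq:sum}
w_i-1=-\sum_{a=0}^{i-2}(i-1-a)D_a .
\end{equation}

\begin{lemma}\label{lem:expansion}
For \(1\le i\le n\) and \(\eps\) sufficiently small,
\[
\log I_i(K)=\frac{w_i-1}{i}-\frac{(n+1)\,i}2\av{(R_iu)^2}+O\bigl(\sqrt\eps\,\sigma^2\bigr).
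\]
\end{lemma}

\begin{proof}
The support function of \(P_EK\) is the restriction of \(h\) to \(E\). By Urysohn's inequality in \(E\),
\[
e(E):=(1+R_iu(E))^i-f_i(E)\ge0 .
\]
Since \((1-\eps)B\subset K\subset(1+\eps)B\), we have \(|f_i-1|\le C\eps\) and \(e\le C\eps\). Since \(\av{R_iu}=0\), estimate \eqref{eq:w} gives
\[
\av e=1-w_i+O\bigl(\av{u^2}\bigr)\le C\sigma^2 .
\]
As \(e\) is nonnegative, it follows that \(\av{e^2}\le C\eps\sigma^2\). Now
\[
f_i-1=iR_iu+O(\eps|R_iu|)-e,
\]
and therefore
\[
\av{(f_i-1)^2}=i^2\av{(R_iu)^2}+O\bigl(\sqrt\eps\,\sigma^2\bigr).
\]
Taylor's formula gives
\[
\av{f_i^{-n}}=1-n(w_i-1)+\frac{n(n+1)}2\av{(f_i-1)^2}+O(\eps\sigma^2).
\]
The right-hand side is \(1+O(\sigma^2)\), and \(\sigma^4\le5\eps\sigma^2\). Taking logarithms proves the lemma.
\end{proof}

For \(0\le a\le k-2\), let
\[
\gamma_a:=\frac{k-1-a}{k}-\frac{(j-1-a)_+}{j}.
\]
These numbers are positive, \(\gamma_0=\frac1j-\frac1k\), and \(\sum_a\gamma_a=\frac{k-j}2\). By Lemma~\ref{lem:expansion} and \eqref{eq:sum},
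\begin{equation}\label{eq:N}
\log\frac{I_j(K)}{I_k(K)}=\mathcal N(u)+O\bigl(\sqrt\eps\,\sigma^2\bigr),
\qquad
\mathcal N(u):=\sum_{a=0}^{k-2}\gamma_aD_a-\cR(u).
\end{equation}
If \(u=t\phi\) with \(\phi\) smooth, then \(D_a=t^2\cD(\phi)+O(t^3)\), so \(Q\) is the Hessian of \(\log(I_j/I_k)\) at the ball. For general \(u\), the functional \(\mathcal N\) takes its place.

Call \(K\) \emph{normalized} if \(u_0=u_1=u_2=0\). The local problem now comes down to the following statement.

\begin{proposition}\label{prop:coercive}
Let \((j+2)(k+2)>n+2\). There are \(\eps_1,\eta>0\) such that \(\mathcal N(u)\ge\eta\sigma^2\) for every normalized convex body with \(\eps\le\eps_1\).
\end{proposition}

By \eqref{eq:N}, after decreasing \(\eps_1\), these bodies satisfy
\begin{equation}\label{eq:local}
\frac{I_j(K)}{I_k(K)}-1\ge\log\frac{I_j(K)}{I_k(K)}\ge\frac\eta2\,\sigma^2\ge\frac\eta2\,\daff(K)^2 .
\end{equation}
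The condition on the indices always holds when \(k=n\).

\section{Proof of Proposition~\ref{prop:coercive}}\label{sec:coercive}

\subsection{Spectral gap}

In Section~\ref{sec:spectral} we show that, for \(\av u=0\),
\begin{equation}\label{eq:Rspec}
\cR(u)=\frac{k-j}2\sum_{m\ge1}\vartheta_m\,\cD(u_{2m}),
\end{equation}
where \(\vartheta_1=1\) and
\begin{equation}\label{eq:gap}
1-\vartheta_2=\frac{n+4}{n+3}\left(1-\frac{n+2}{(j+2)(k+2)}\right),
\qquad
0\le\vartheta_m\le\frac{n+3}{n+2m-1}\,\vartheta_2\quad(m\ge2).
\end{equation}
Hence \(Q\) is coercive on the harmonics of degree at least three when \((j+2)(k+2)>n+2\). The next lemma transfers this property to \(\mathcal N\).

\begin{lemma}\label{lem:lsc}
Let \(K\) be normalized with \(\eps\le\eps_0\). Let \(L\ge3\) and \(\phi=u_3+\dots+u_L\). Then
\[
D_a\ge\cD(\phi)-C_L\sqrt\eps\,\sigma^2,\qquad 0\le a\le n-2 .
\]
\end{lemma}

\begin{proof}
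We may assume that \(\sigma>0\). Constants in this proof may depend on \(L\). Since \(\phi\) lies in a fixed space of finite dimension, \(\|\phi\|_{C^2}\le C\sigma\). We can therefore choose \(M=C'\sigma\) so that
\[
\chi_\pm:=M\pm\phi
\]
are support functions with values in \([M/2,2M]\). Put
\begin{align*}
v_a(f,g)&=v\bigl(f,g,h[a],1[n-2-a]\bigr),&&0\le a\le n-2,\\
\widetilde v_a(f,g,\chi)&=v\bigl(f,g,\chi,h[a],1[n-3-a]\bigr),&&0\le a\le n-3 .
\end{align*}
By multilinearity,
\begin{equation}\label{eq:step}
\widetilde v_a(f,g,1)=v_a(f,g),\qquad
\widetilde v_a(f,g,u)=v_{a+1}(f,g)-v_a(f,g).
\end{equation}
Also \(v_a(u,u)=-D_a\) and \(v_a(u,1)=w_{a+1}-w_a\), and both are \(O(\sigma^2)\) by \eqref{eq:w}.

We first prove by induction on \(a\) that
\begin{equation}\label{eq:cross}
v_a(u,\phi)=-\cD(\phi)+O(\sigma^3).
\end{equation}
For \(a=0\), this holds without error by \eqref{eq:D} and orthogonality. Suppose that it holds for some \(a\le n-3\). Then \(v_a(u,\phi)=O(\sigma^2)\), so
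\[
\widetilde v_a(u,1,\chi_\pm)=Mv_a(u,1)\pm v_a(u,\phi)=O(\sigma^2).
\]
By monotonicity, \(\widetilde v_a(1,1,\chi_\pm)\ge2^{-n}M\). We apply \eqref{eq:AF} with \(f=u\) and \(\mathcal C=(\chi_\pm,h[a],1[n-3-a])\), and obtain
\[
-MD_a\pm\widetilde v_a(u,u,\phi)=\widetilde v_a(u,u,\chi_\pm)\le\frac{C\sigma^4}{M}\le C\sigma^3 .
\]
This holds for both signs, and \(M|D_a|\le C\sigma^3\). Hence \(|\widetilde v_a(u,u,\phi)|\le C\sigma^3\). By \eqref{eq:step}, this is \eqref{eq:cross} for \(a+1\).

Next, write \(\phi=(\chi_+-\chi_-)/2\) and use \eqref{eq:sup} to get \(|\widetilde v_b(\phi,\phi,u)|\le C\eps M^2\). Together with \eqref{eq:step}, \eqref{eq:cross} and \(\av\phi=0\), this gives
\begin{equation}\label{eq:diag}
v_a(\phi,\phi)=-\cD(\phi)+O(\eps\sigma^2),
\qquad
v_a(\phi,1)=\sum_{b<a}v_b(u,\phi)=O(\sigma^2).
\end{equation}

Finally, \(u-\phi+(1+M)=h+\chi_-\) is a support function. Thus \eqref{eq:AF} applies to \(f=u-\phi\) and \(\mathcal C=(h[a],1[n-2-a])\). Since \(v_a(1,1)=w_a\ge2^{-n}\), it yields
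\[
-D_a-2v_a(u,\phi)+v_a(\phi,\phi)\le2^n\bigl(v_a(u,1)-v_a(\phi,1)\bigr)^2\le C\sigma^4 .
\]
By \eqref{eq:cross} and \eqref{eq:diag}, we conclude that \(D_a\ge\cD(\phi)-C(\sigma^3+\eps\sigma^2)\). The lemma follows from \eqref{eq:grad}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coercive}}

\begin{proof}
By \eqref{eq:gap}, we have \(\vartheta_2<1\), and we can fix \(L=L(n)\ge4\) such that \((k-j)\vartheta_m\le\gamma_0\) whenever \(2m>L\). Let \(\phi\) be as in Lemma~\ref{lem:lsc}. Since \(u_2=0\), formula \eqref{eq:Rspec} gives
\[
\cR(u)\le\frac{k-j}2\,\vartheta_2\,\cD(\phi)+\frac{\gamma_0}2\,\cD(u-\phi).
\]
We use the identity \(D_0=\cD(\phi)+\cD(u-\phi)\) for \(a=0\), and Lemma~\ref{lem:lsc} for \(a\ge1\). This gives
\[
\sum_{a=0}^{k-2}\gamma_aD_a\ge\frac{k-j}2\,\cD(\phi)+\gamma_0\,\cD(u-\phi)-C\sqrt\eps\,\sigma^2 .
\]
Subtracting,
\[
\mathcal N(u)\ge\frac{k-j}2(1-\vartheta_2)\,\cD(\phi)+\frac{\gamma_0}2\,\cD(u-\phi)-C\sqrt\eps\,\sigma^2 .
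\]
By \eqref{eq:Dspec}, the first two terms add up to at least \(c\sigma^2\). The last term is absorbed when \(\eps\) is small.
\end{proof}

\section{Qualitative compactness and global affine stability}\label{sec:global}

To remove the affine invariance we use the minimal mean width position, whose isotropy is due to Giannopoulos--Milman \cite{GM00}. Call \(K\) \emph{canonical} if it is normalized and minimizes \(w_1/I_n\) among its affine images.

\begin{lemma}\label{lem:position}
Every convex body has a canonical affine image. Every canonical body satisfies \(K\subset CB\) and \(I_n(K)\ge1/n\).
\end{lemma}

\begin{proof}
The mean width is comparable to the diameter, so \(w_1(TK)\to\infty\) as \(T\) leaves the compact subsets of \(SL(n)\). Hence the minimum over \(SL(n)\) is attained, and we may assume that it is attained at \(K\). For a symmetric matrix \(A\) with zero trace, a change of variables gives
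\[
\av{h_K(e^{tA}\theta)}=\av{h_K(\theta)\,|e^{-tA}\theta|^{-n-1}}.
\]
Differentiating at \(t=0\), we get \(\av{h_K(\theta)\,\theta\cdot A\theta}=0\), that is, \(u_2=0\). A translation makes \(u_1=0\), and a dilation makes \(u_0=0\).

If \(K\) is canonical, then \(w_1=1\), so the diameter of \(K\) is bounded. The condition \(u_1=0\) says that the Steiner point of \(K\), which belongs to \(K\), is the origin. Thus \(K\subset CB\). By John's theorem, some affine image of \(K\) has \(w_1/I_n\le n\), and so \(I_n(K)\ge1/n\).
\end{proof}

\begin{proposition}\label{prop:compact}
Let \(1\le k\le n-1\), and let \(K_\nu\) be canonical bodies with \(\delta_k(K_\nu)\to0\). Then \(\|h_{K_\nu}-1\|_\infty\to0\).
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:position} and Blaschke's selection theorem, every subsequence has a further subsequence converging to a convex body \(K\). The limit is again canonical. The functionals \(I_k\) are monotone, homogeneous and translation invariant, hence continuous on convex bodies. Therefore \(\delta_k(K)=0\), and \(K\) is an ellipsoid by \eqref{eq:MY}. It follows that \(w_1(K)/I_n(K)=1\), so \(K\) is a ball. Since \(K\) is normalized, \(K=B\).
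\end{proof}

We also note that there is \(\sigma_0>0\) such that, for every convex body,
\begin{equation}\label{eq:sigma0}
\|h_K-1\|_{H^1}\le\sigma_0\quad\Longrightarrow\quad\|h_K-1\|_\infty\le\eps_0 .
\end{equation}
Indeed, \(\av{|h_K|}\ge c|x|\) for every \(x\in K\). An \(L^2\) bound on \(h_K\) thus bounds its Lipschitz constant, and the Arzel\`a--Ascoli theorem applies.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
All terms of \eqref{eq:main} are affine invariant. For the lower bound, we may assume that \(K\) is canonical. By Proposition~\ref{prop:compact}, there is \(\delta_0>0\) such that \(\delta_k(K)\le\delta_0\) implies \(\eps\le\eps_1\). In that case we apply \eqref{eq:local} to the pair of indices \((k,n)\). If \(\delta_k(K)>\delta_0\), we use \(\daff(K)\le1\).

We turn to the upper bound. By monotonicity and affine invariance,
\begin{equation}\label{eq:trivial}
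\delta_k(K)\le\dBM(K)-1\le n-1 .
\end{equation}
This settles the case \(\daff(K)\ge\sigma_0\). Otherwise, replace \(K\) by any affine image with \(\sigma\le\sigma_0\). By \eqref{eq:alex}, \eqref{eq:sigma0} and Lemma~\ref{lem:radial},
\[
I_k(K)\le w_k^{1/k}\le\av h\le I_n(K)+C\sigma^2 .
\]
Since \(I_n(K)\ge1/2\), we get \(\delta_k(K)\le C\sigma^2\). It remains to take the infimum over these images.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:metrics}}

\begin{proof}
Since \(\mathcal A\le2\) and \(\dBM\le n\), we may assume that \(\daff(K)<\sigma_0\). Take any affine image with \(\sigma\le\sigma_0\). By Lemma~\ref{lem:radial},
\[
|K\triangle B|\le C\av{|\rho-1|}\le C\av{|u|}+C\av{h-\rho}\le C\sigma .
\]
Replacing \(B\) by its dilate of volume \(|K|\) at most doubles the left-hand side. Hence \(\mathcal A(K)\le C\daff(K)\).

Let \(n\ge4\). As in \cite{Fug89}, it follows from \eqref{eq:grad} that \(|u|\ge\eps/2\) on a spherical cap of radius \(\sqrt\eps/4\). The Sobolev inequality on \(\Sn\), with exponent \(2(n-1)/(n-3)\), then gives
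\[
\sigma^2\ge c\,\eps^2\eps^{\frac{n-3}2}=c\,\eps^{\frac{n+1}2}.
\]
Since \(\dBM(K)\le(1+\eps)/(1-\eps)\), both inequalities follow from Theorem~\ref{thm:main}.

To see that the exponent \(2\) is optimal, fix \(0\ne Y\in\cH_3\), and let \(h_K=1+tY\) with \(t>0\) small. Then \(\delta_k(K)\le Ct^2\) and \(I_n(K)\ge1-Ct^2\). Let \(\mathcal E\) be an ellipsoid with center \(x\), and let \(K'=2x-K\). Then
\[
|K\triangle\mathcal E|\ge\tfrac12|K\triangle K'|=|K|-|K\cap K'| .
\]
If \(K\cap K'\) is not empty, the support function of \((K\cap K')-x\) is at most \(1-|tY(\theta)-x\cdot\theta|\). The average of this function is at most \(1-ct\), because \(Y\) is not linear. By Urysohn's inequality, \(|K\cap K'|\le\kappa_n(1-ct)^n\). Hence \(\mathcal A(K)\ge c't\).

For the second exponent, let \(K=B\cap\{|x_1|\le1-t\}\). Then \(I_k(K)\le1\) and \(I_n(K)\ge1-Ct^{(n+1)/2}\), so \(\delta_k(K)\le Ct^{(n+1)/2}\). As \(K\) is symmetric, there is a centered ellipsoid \(\mathcal E\) with \(\mathcal E\subset K\subset\lambda\mathcal E\) and \(\lambda=\dBM(K)\). The two points \((1-t)e_1\pm\sqrt t\,e_2\) lie in \(K\), and their midpoint lies on \(\partial K\). The parallelogram law for the norm of \(\mathcal E\subset B\) gives \(\lambda^2\ge1+t\).
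\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}(i)}

\begin{proof}
We may assume that \(K\) is canonical. If \(\dBM(K)-1\) is small enough, then \(\eps\le\eps_1\) by \eqref{eq:trivial} and Proposition~\ref{prop:compact}. Now apply \eqref{eq:local}.
\end{proof}

\section{Spectral decomposition of the affine Hessian}\label{sec:spectral}

We now prove \eqref{eq:Rspec} and \eqref{eq:gap}, and then treat the indices for which \(Q\) is not coercive.

\subsection{Funk--Hecke analysis of the variance}

Choose \(E\in G_{n,i}\) at random, and then choose \(\theta,\theta'\) independently and uniformly in \(\Sn\cap E\). The expectation of \(u(\theta)u(\theta')\) is \(\av{(R_iu)^2}\). The law of the pair is rotation invariant, and \(\theta\cdot\theta'\) has the law of a coordinate \(y\) on \(\mathbb S^{i-1}\). By the Funk--Hecke formula \cite[Theorem~1.2.9]{DX13},
\[
\av{(R_iu)^2}=\sum_{\ell\ge0}\tau_{i,\ell}\av{u_\ell^2},
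\qquad
\tau_{i,\ell}=\av{P_\ell(y)}_{\mathbb S^{i-1}},
\]
where \(P_\ell\) is the zonal polynomial of \(\cH_\ell\) with \(P_\ell(1)=1\). These multipliers are classical, and we recall their computation.

They vanish for odd \(\ell\). Write \((a)_m=a(a+1)\cdots(a+m-1)\). For even degrees,
\[
P_{2m}(y)={}_2F_1\Bigl(-m,\,m+\tfrac n2-1;\,\tfrac{n-1}2;\,1-y^2\Bigr),
\qquad
\av{(1-y^2)^b}=\frac{(\frac{i-1}2)_b}{(\frac i2)_b}.
\]
Saalsch\"utz's formula \cite[Theorem~2.2.6]{AAR99} therefore gives
\[
\tau_{i,2m}={}_3F_2\left(\begin{matrix}-m,\ m+\frac n2-1,\ \frac{i-1}2\\ \frac{n-1}2,\ \frac i2\end{matrix}\,;1\right)
=\frac{(\frac12)_m\,(\frac{n-i}2)_m}{(\frac{n-1}2)_m\,(\frac i2)_m}.
\]
Thus \(i\,\tau_{i,2m}=g_m(i)\), where
\[
g_m(x):=x\prod_{b=0}^{m-1}\frac{(2b+1)(n-x+2b)}{(x+2b)(n-1+2b)},\qquad 1\le x\le n .
\]
In view of \eqref{eq:Dspec} and \eqref{eq:R}, formula \eqref{eq:Rspec} holds with
\begin{equation}\label{eq:theta}
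\vartheta_m=\frac{(n^2-1)\bigl(g_m(j)-g_m(k)\bigr)}{(k-j)(2m-1)(n+2m-1)}.
\end{equation}

\subsection{Degrees two and four}

Since \(g_1(x)=(n-x)/(n-1)\), we have \(\vartheta_1=1\). This is the cancellation forced by affine invariance. Next,
\[
\frac{n^2-1}3\,g_2(x)=\frac{(n-x)(n-x+2)}{x+2}=\frac{(n+2)(n+4)}{x+2}+x-2n-4 .
\]
Hence
\[
\vartheta_2=\frac1{n+3}\left(\frac{(n+2)(n+4)}{(j+2)(k+2)}-1\right),
\]
which is the first part of \eqref{eq:gap}. This is the threshold found in \cite{CLXX26}.

\subsection{The higher even sectors}

\begin{lemma}\label{lem:higher}
For \(m\ge2\), the sequence \(\bigl(g_m(j)-g_m(k)\bigr)/(2m-1)\) is nonnegative and nonincreasing.
\end{lemma}

\begin{proof}
For \(1\le x<n\) we have \(-g_m'=g_m\lambda_m>0\), where
\[
\lambda_m=\sum_{b=0}^{m-1}\frac1{n-x+2b}+\sum_{b=1}^{m-1}\frac1{x+2b}.
\]
Put \(s=x+2m\), so that \(s\ge2m+1\). Then \(g_{m+1}/g_m\le(2m+1)/s\), and
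\[
\lambda_{m+1}-\lambda_m=\frac1{n-x+2m}+\frac1s,
\qquad
\lambda_m\ge\frac m{n-x+2m}+\frac{m-1}{s-2}.
\]
Consequently,
\[
\frac{g_{m+1}'}{g_m'}\le\frac{2m+1}{s}\left(1+\max\left\{\frac1m,\ \frac{s-2}{(m-1)s}\right\}\right).
\]
The right-hand side is decreasing in \(s\) for \(s\ge4\). At \(s=2m+1\), both entries of the maximum are at most \(2/(2m-1)\), because \(m\ge2\). Therefore
\[
0<\frac{-g_{m+1}'}{2m+1}\le\frac{-g_m'}{2m-1},
\]
and we integrate from \(j\) to \(k\).
\end{proof}

\subsection{Kernel identification}

Lemma~\ref{lem:higher} and \eqref{eq:theta} give the second part of \eqref{eq:gap}. When \((j+2)(k+2)>n+2\), it follows that \(Q\ge0\) on functions of mean zero and that
\[
\ker Q=\cH_1\oplus\cH_2 .
\]
Together with the constants, this is the tangent space at \(B\) to the family of ellipsoids.

\subsection{Proof of Theorem~\ref{thm:chain}(ii)}

\begin{proof}
For small \(|t|\), let \(K_t\) be the convex body with support function \(1+t\theta_1^4\). For \(E\in G_{n,i}\), put \(\zeta=|P_Ee_1|^2\). Then \(f_i(E)=F_i(t\zeta^2)\), where \(\kappa_iF_i(s)\) is the volume of the body in \(\R^i\) with support function \(1+sy^4\), and \(y\) is a coordinate on \(\mathbb S^{i-1}\).

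We have \(F_1(s)=1+s\). For \(i\ge2\), the principal radii of curvature of this body are \(1+12sy^2-15sy^4\) and, with multiplicity \(i-2\), \(1-3sy^4\). Hence
\[
F_i'(s)=i\av{y^4(1-3sy^4)^{i-2}(1+12sy^2-15sy^4)}.
\]
Using \(\av{y^{2m}}=(\frac12)_m/(\frac i2)_m\), we obtain, for every \(i\ge1\),
\[
F_i(s)=1+\frac{3s}{i+2}-\frac{135(i-1)s^2}{2(i+2)(i+4)(i+6)}+\frac{8505(i-1)(i-2)s^3}{2(i+2)(i+4)\cdots(i+10)}+O(s^4).
\]
Let \(N_4=n(n+2)(n+4)(n+6)\) and \(N_6=N_4(n+8)(n+10)\). Since \(\av{\zeta^m}=(\frac i2)_m/(\frac n2)_m\), we find
\[
\av{f_i^{-n}}=1-ni\,(\alpha_1t+\alpha_2t^2+\alpha_3t^3)+O(t^4),
\]
where
\begin{align*}
\alpha_1&=\frac3{n(n+2)},\qquad
\alpha_2=-\frac9{2N_4}\left[15(i-1)+(n+1)\frac{(i+4)(i+6)}{i+2}\right],\\
\alpha_3&=\frac9{2N_6}\biggl[945(i-1)(i-2)+45(n+1)\frac{(i-1)(i+8)(i+10)}{i+2}\\
&\qquad\qquad+(n+1)(n+2)\frac{(i+4)(i+6)(i+8)(i+10)}{(i+2)^2}\biggr].
\end{align*}
Thus \(\log I_i(K_t)=\alpha_1t+\beta_2t^2+\beta_3t^3+O(t^4)\), with
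\[
\beta_2=\alpha_2+\frac{ni}2\alpha_1^2,
\qquad
\beta_3=\alpha_3+ni\,\alpha_1\alpha_2+\frac{(ni)^2}3\alpha_1^3 .
\]
Put \(x=i+2\) and \(N=n+2\). Up to terms that do not depend on \(i\),
\begin{align*}
\beta_2&=-\frac{36(N-1)}{N_4}\left(\frac xN+\frac1x\right),\\
\beta_3&=\frac{72(N-1)}{N^2N_6}\biggl[4(7N-12)x^2+(24N^2-319N+192)x\\
&\qquad\qquad\qquad+(28N^2-363N+144)\frac Nx+\frac{24N^3}{x^2}\biggr].
\end{align*}

If \((j+2)(k+2)<N\), then \(\beta_2\) is smaller at \(i=j\) than at \(i=k\). Hence \(I_j(K_t)<I_k(K_t)\) for small \(t\ne0\), as in \cite{CLXX26}.

If \((j+2)(k+2)=N\), the two values of \(\beta_2\) agree, and the map \(x\mapsto N/x\) exchanges \(j+2\) and \(k+2\). Subtracting the two values of \(\beta_3\) gives
\[
\log\frac{I_j(K_t)}{I_k(K_t)}=\frac{288(n+1)(n-10)(k-j)(j+1)(k+1)}{(n+2)^2N_6}\,t^3+O(t^4).
\]
Here \(n\ge10\), with equality only for \((j,k)=(1,2)\). In every other case the right-hand side is negative for small \(t<0\).
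\end{proof}

\end{document}
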